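\documentclass{amsart}
\usepackage{amssymb,mathtools}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[Generalized Benjamin-Ono equations on the circle]{Well-posedness below $H^{3/4}$ and ill-posedness in the energy space for generalized Benjamin-Ono equations on the circle}
\author{Claude}
\date{Autonomous unpublished manuscript}

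\begin{abstract}
We study periodic generalized Benjamin-Ono equations with nonlinearity of degree at least four. We prove unconditional local well-posedness in $H^s(\T,\R)$ for $s>6/11$. The previous range, due to Kim--Schippa and Molinet--Tanaka, was $s\ge3/4$. The solutions are global in the defocusing case and for small data. We also show that well-posedness does not extend to the energy space, nor to all $s>1/2$: for some $s_*>1/2$, smooth solutions with data converging in $H^{s_*}$ can have two different limits.
\end{abstract}
\maketitle

\section{Introduction}

This article concerns the Cauchy problem for the \emph{$k$-generalized Benjamin-Ono equation}
\begin{equation}\label{gbo}
\left\{\begin{array}{cl}
\p_tu+\HH\p_{xx}u&=\p_xf(u),\quad(t,x)\in\R\times\T,\\
u(0)&=u_0\in H^s(\T,\R),
\end{array}\right.
\end{equation}
where $f(u)=\mp u^k$, $k\ge4$, $\T=\R/2\pi\Z$, and the Hilbert transform $\HH$ has symbol $-i\operatorname{sgn}\xi$.

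Smooth data have smooth solutions, which persist while the $H^3$-norm is bounded \cite{ABFS}. \emph{Local well-posedness} means that their data-to-solution map extends continuously from each ball of $H^s$ to $C([0,T],H^s)$, with $T$ depending on the radius. It is \emph{unconditional} if distributional solutions are unique in $L^\infty_TH^s$. The flow conserves the mean, the mass $\int u^2$, and the energy
\[
\int_\T\frac{u\HH\p_xu}2\pm\frac{u^{k+1}}{k+1}\,dx.
\]
These control the norm of the \emph{energy space} $H^{1/2}$ for small data, and for all data in the \emph{defocusing} case $f(u)=-u^k$, $k$ odd. The scaling critical regularity $\frac12-\frac1{k-1}$ lies below $1/2$.

On the real line, local well-posedness in the energy space is known for every $k$. We refer to Tao \cite{Tao} and Ionescu--Kenig \cite{IK} for $k=2$, Kenig--Takaoka \cite{KT} for $k=3$, and Vento \cite{Ve} for $k\ge4$.

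On the circle, the case $k=2$ is treated in \cite{Mo,GKT}, and Guo--Lin--Molinet \cite{GLM} reached $H^{1/2}$ for $k=3$. For $k\ge4$, Molinet--Ribaud \cite{MR} obtained local well-posedness in $H^1$. Kim--Schippa \cite{KS} lowered this to $s\ge3/4$. They also proved existence and a priori estimates for $s>1/2$, globally in time if $k=4$ and the data are small. Molinet--Tanaka \cite{MT1,MT2} proved unconditional well-posedness for $s\ge3/4$. Their global results, and the improvements of Shin \cite{Sh}, need stronger dispersion than that of \eqref{gbo}.

We now state our results. The first lowers the threshold $3/4$.

\begin{thm}[Local well-posedness]\label{T1}
Let $k\ge4$ and $s>6/11$. Then \eqref{gbo} is unconditionally locally well-posed in $H^s(\T)$.
\end{thm}

The second shows that the energy norm controls all higher norms.

\begin{thm}[Global well-posedness]\label{T2}
Let $k\ge4$ and $s>1/2$. A smooth solution with $\|u\|_{L^\infty_TH^{1/2}}\le R$ satisfies $\|u(t)\|_{H^s}\le Ce^{Ct}\|u_0\|_{H^s}$ on $[0,T]$, where $C=C(s,R)$. If \eqref{gbo} is defocusing, or if $\|u_0\|_{H^{1/2}}$ is small, the solutions of Theorem \ref{T1} are global.
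\end{thm}

In view of these bounds one might expect well-posedness for all $s>1/2$, or even for $s=1/2$. This is false.

\begin{thm}[Ill-posedness in the energy space]\label{T3}
Let $k\ge4$, with either sign in \eqref{gbo}. There is $s_*=s_*(k)>1/2$ with the following property. There are arbitrarily small $u_0\in H^{s_*}(\T)$, a time $T>0$, and two sequences of smooth solutions converging in $C([0,T],H^{s_*})$ to solutions $u,\tilde u$ with $u(0)=\tilde u(0)=u_0$, such that $u$ and $\tilde u$ coincide on no interval $[0,T']$, $T'>0$. In particular, \eqref{gbo} is not locally well-posed in $H^s(\T)$ for any $s\le s_*$.
\end{thm}

\emph{Comments on Theorems \ref{T1}--\ref{T3}.}

\emph{1. The exponent $6/11$.} Three waves of frequency $\lambda^{1/2}$ can produce a potential of size $\lambda^\theta$, $\theta=1-3s/2$, which travels with a wave of frequency $\lambda$. We show that, after a gauge transform, the latter wave behaves like a free one for time $\lambda^{-\theta}$. The time scale in \cite{KS,MT1,MT2} is $\lambda^{-1}$. Interactions of four high frequencies then require $2s-1>\theta/2$, that is, $s>6/11$.

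\emph{2. The remaining range.} Our $s_*$ is very close to $1/2$, and we do not compute it. The range $s_*<s\le6/11$ remains open. We do not claim that $6/11$ is optimal.

\emph{3. The condition $k\ge4$.} Theorem \ref{T3} is false for $k\le3$ by \cite{Mo,GLM}. Its proof uses that $f'''$ is not constant.

\smallskip
Theorems \ref{T1} and \ref{T2} combine short-time estimates \cite{KTz,KS,MT2} and the use of the resonance function \cite{MV,KS} with a variant of Tao's gauge transform \cite{Tao}. As explained in \cite{KS}, the time derivative of the usual gauge contains bad High$\times$High$\to$Low interactions. We leave those interactions out of the gauge and treat them by a trilinear estimate.

Theorem \ref{T3} is proved by an iteration with the following key steps. Given a smooth background solution, we add three waves of much higher frequency. Two of them resonate with the background and create a deep periodic potential. The third is trapped in two adjacent wells, where it is exponentially unstable for a short time. Its unstable mode acts on the unstable mode built in the previous step. Thus a tiny difference at a very high frequency is amplified and passed down, one scale at a time. The existence of the downward coupling is deduced from the much simpler upward coupling, using conservation of the symplectic form.

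Non-uniqueness caused by instability or by a cascade from high to low frequencies is known in fluid dynamics; see \cite{Vi,CP}. A different construction of non-unique weak solutions, for periodic gKdV, is given in \cite{GMPR}. We use nonlinear geometric optics in the style of \cite{JMR}, and the tight-binding approximation (cf. \cite{PS,Sa}).

\textit{Outline of the paper.} Section \ref{S2} contains the short-time estimates. In Section \ref{S3} we deduce the theorems from three propositions. Two of them are proved in Sections \ref{S4} and \ref{S5}. The third, which is the construction behind Theorem \ref{T3}, occupies Sections \ref{S6}--\ref{S9}. All constants may depend on $k$.

\section{Function spaces and short-time estimates}\label{S2}

Let $P_N$, $N\in2^{\mathbb N_0}$, be smooth Littlewood-Paley projectors. We write $\av g$ for the spatial mean, $N^{0+}$ for an arbitrarily small power, and $|I|_N=|I|+N^{-1}$ for an interval $I\subseteq[0,T]\subseteq[0,1]$. For $g$ of frequency $\sim N$, set
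\[
\|g\|_{F_N}=\|g\|_{L^\infty_TL^2}+N^{-1}\|(\p_t+\HH\p_{xx})g\|_{L^\infty_TL^2}.
\]
By Duhamel's formula, Lebesgue space estimates for free solutions transfer to $F_N$ on intervals of length $N^{-1}$. We recall Bourgain's estimates \cite{Bo}
\begin{equation}\label{Bo}
\|e^{it\p_{xx}}y\|_{L^4(I\times\T)}\lesssim|I|^{1/8}\|y\|_{L^2},\qquad
\|e^{it\p_{xx}}P_{\le N}y\|_{L^6(I\times\T)}\lesssim N^{0+}\|y\|_{L^2}.
\end{equation}

\begin{lem}[Bilinear and trilinear estimates]\label{bil}
Let $\|g_i\|_{F_{N_i}}\le1$, $N_1\gtrsim N_2$, and suppose $||\xi_1|-|\xi_2||\gtrsim N_1$ on the Fourier supports. Let $\|z\|_{F_\lambda}\le1$, $\lambda\gg N_1$. Then
\[
\|g_1g_2\|_{L^2(I\times\T)}\lesssim|I|_{N_1}^{1/2},\qquad
\|zg_1g_2\|_{L^2(I\times\T)}\lesssim|I|_{N_1}^{1/2}(1+N_1N_2/\lambda)^{1/2}.
\]
\end{lem}
\begin{proof}
We may assume that $|I|=N_1^{-1}$ and that $g_1,g_2$ are free solutions. The first bound is then \cite[Proposition 2.3]{KS}. For the second, cut $I$ into intervals $I_j$ of length $\lambda^{-1}$, on which we may take $z$ free. Let $\chi_j(t)$ be Schwartz majorants of $1_{I_j}$ with frequencies $O(\lambda)$. The space-time spectrum of $\chi_jg_1g_2$ lies within $O(\lambda+N_1N_2)$ of the characteristic curve. Hence at most $O(1+N_1N_2/\lambda)$ modes of $z$ contribute to a given space-time frequency of $z\chi_jg_1g_2$. Apply Cauchy--Schwarz, and sum using $\sum_j\|\chi_jg_1g_2\|_{L^2}^2\lesssim N_1^{-1}$.
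\end{proof}

\begin{lem}[Multilinear estimate]\label{mult}
Let $n\ge4$, $M_1\sim M_2\ge\dots\ge M_n$, and $\|g_i\|_{F_{M_i}}\le1$. Then
\[
\Big|\int_I\!\int\prod_ig_i\Big|\lesssim\frac{\prod_iM_i^{1/2}}{M_1M_3}\times
\begin{cases}|I|_{M_1}&\text{if }M_4\ll M_1,\\ \prod_{i\le4}\|g_i\|_{L^4(I\times\T)}&\text{if }M_4\sim M_1.\end{cases}
\]
\end{lem}
\begin{proof}
If $M_3\gg M_4$, the resonance function $\Omega=\sum\xi_i|\xi_i|$ has size $M_1M_3$. Integrate by parts in time, and estimate the two highest Fourier transforms in $\ell^2$ and the others in $\ell^1$. If $M_1\gg M_3\sim M_4$, apply the bilinear estimate to $g_1g_3$ and $g_2g_4$. If $M_1\sim M_4$, apply H\"older's inequality. In the last two cases the remaining factors are bounded by Bernstein's inequality.
\end{proof}

\begin{lem}\label{hold}
Suppose $\|w(t)\|_{L^2}\le1$ and $\|w(t)-e^{i(t-t')\p_{xx}}w(t')\|_{L^2}\le(|t-t'|/|I|)^{1/3}$ on $I$. Then $\|w\|_{L^4(I\times\T)}\lesssim|I|^{1/8}$ and $\|P_{\le N}w\|_{L^6(I\times\T)}\lesssim N^{0+}$.
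\end{lem}
\begin{proof}
Let $w_j$ be free on each of the $2^j$ dyadic subintervals of $I$, and equal to $w$ at their left endpoints. Then $w_j-w_{j-1}$ consists of $2^j$ free pieces of size $O(2^{-j/3})$. Use \eqref{Bo} and $\sum_j2^{j/4-j/3}<\infty$.
\end{proof}

\section{Proof of main results}\label{S3}

The theorems follow from three propositions, which are proved in the later sections.

\begin{prop}[Energy estimate for solutions]\label{Psol}
Let $r>1/2$, $T\le1$, and let $u$ be a smooth solution with $\|u\|_{L^\infty_TH^{1/2}}\le R$. Then, for some $c>0$,
\[
\|u\|_{L^\infty_TH^r}^2\le C(r)\|u_0\|_{H^r}^2+C(r,R)T^c\|u\|_{L^\infty_TH^r}^2.
\]
\end{prop}

\begin{prop}[Energy estimate for differences]\label{Pdiff}
Let $6/11<s<3/5$, $T\le1$, and $B=B^{s-1}_{2,\infty}(\T)$. Distributional solutions with $\|u_i\|_{L^\infty_TH^s}\le R$ satisfy
\[
\|u_1-u_2\|_{L^\infty_TB}\lesssim_R\|u_1(0)-u_2(0)\|_B.
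\]
\end{prop}

\begin{prop}[Separating solutions]\label{Psep}
There is $s_0>1/2$ such that for every $\eta>0$ there are $d>0$ and smooth solutions $U_n,\tilde U_n$ on $[0,T_n]$, $\frac18\le T_n\le\frac14$, bounded by $\eta$ in $L^\infty H^{s_0}$, with
\[
\|U_n(0)-\tilde U_n(0)\|_{H^{-1/2}}\to0,\qquad\|U_n-\tilde U_n\|_{L^\infty H^{-1/2}}\ge d.
\]
\end{prop}

\emph{A priori estimates.} By Proposition \ref{Psol} and a continuity argument, smooth solutions are bounded in $H^s$, $s>1/2$, for a time depending only on $\|u_0\|_{H^s}$. Iterating the proposition gives the estimate in Theorem \ref{T2}. In particular, solutions stay smooth while the $H^{1/2}$-norm is bounded. The global assertion follows from the conservation laws, because the argument below works on any interval on which this norm is bounded.

\emph{Local well-posedness.} Fix $s'\in(6/11,3/5)$, $s'\le s$. Proposition \ref{Pdiff} at regularity $s'$ gives uniqueness. For the rest we use the Bona--Smith method with frequency envelopes (cf. \cite{IT}). Let $u^j$ have data $P_{\le2^j}u_0$, and put $c_j=\sum_i2^{-|i-j|/2}\|P_{2^i}u_0\|_{H^s}$. The difference estimate and the a priori estimate in $H^{s+1}$ give
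\[
\|P_{2^i}(u^{j+1}-u^j)\|_{L^\infty_TH^s}\lesssim2^{-|i-j|}c_j.
\]
So $u^j$ converges in $C_TH^s$ to a solution, uniformly for $u_0$ in compact subsets of $H^s$. Each map $u_0\mapsto u^j$ is continuous by interpolation. This proves Theorems \ref{T1} and \ref{T2}.

\emph{Ill-posedness.} Let $1/2<s_*<s_0$. After passing to a subsequence, $T_n\to T$, and $U_n,\tilde U_n$ converge in $C([0,T],H^{s_*})$ by Arzel\`a--Ascoli. (They are global and locally bounded in $H^{s_0}$ by Theorem \ref{T2}.) The limits are distinct solutions with the same data. Take as initial time the last time up to which they coincide. This proves Theorem \ref{T3}.

\section{Strichartz estimates for solutions}\label{S4}

Let $1/2\le s<3/5$, $\epsilon=s-\frac12$, and $\theta=1-\frac{3s}2\in(\frac1{10},\frac14]$. Let $u_1,u_2$ be solutions bounded by $R$ in $L^\infty_TH^s$; constants may depend on $R$. The difference $v=u_1-u_2$ solves $\p_tv+\HH\p_{xx}v=\p_x(av)$, where $a$ is a homogeneous polynomial of degree $k-1$ in $u_1,u_2$. By \emph{normalized pieces} we mean
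\[
g=\lambda^sP_\lambda u_i\quad\text{and, if }s>1/2,\quad g=\lambda^{s-1}P_\lambda v/\|v\|_{L^\infty_TB}.
\]
For pieces of $u_i$ we put $a=f'(u_i)$. Standard product estimates give $\|g\|_{F_\lambda}\lesssim1$ if $s>1/2$, and $\|g\|_{F_\lambda}\lesssim\lambda^{0+}$ if $s=1/2$.

\begin{prop}\label{Str}
The normalized pieces satisfy
\begin{equation}\label{L4}
\|g\|_{L^4(I\times\T)}^4\lesssim\lambda^{0+}(|I|^{1/2}+\lambda^{\theta/2}|I|),\qquad\|g\|_{L^6([0,T]\times\T)}\lesssim\lambda^{\theta/6+}.
\end{equation}
\end{prop}

\begin{proof}
By \eqref{Bo}, this holds with $1$ in place of $\theta$. We assume it with an exponent $\theta'\le1$ and prove it with $\theta''=\max(\theta,\theta'/2)$. Finitely many repetitions give the claim.

We may take $\lambda$ large and restrict $g$ to positive frequencies. Let $|I|\le\lambda^{-\theta''}$ and $\mathcal B=\lambda^{0+}(\lambda^{\theta''}|I|_\lambda)^{1/2}$. Then $\lambda^{\theta+}|I|_\lambda\lesssim\mathcal B$, and a product of four $L^4(I\times\T)$-norms at frequency $M$ is $O((1+M/\lambda)^{1/2+}\mathcal B)$. Call $F$ \emph{acceptable} if $|\int_I\int F\bar z|\lesssim\mathcal B$ for all $z$ of frequency $\sim\lambda$ with $\|z\|_{F_\lambda}\lesssim\lambda^{0+}$ and $\|z\|_{L^4(I\times\T)}\lesssim|I|^{1/8}$.

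Expand $a$ into monomials $G=P_{N_1}u\cdots P_{N_{k-1}}u$, where $N_1\ge N_2\ge\dots$ and each $u$ is $u_1$ or $u_2$. Let $a_{lo}$ collect those with $N_1\le\lambda^{9/10}$.

\textbf{Step 1:} \emph{$\mathcal R=(\p_t-i\p_{xx}-a_{lo}\p_x)g$ is acceptable.}
If $N_1\ll\lambda$, then $P_\lambda\p_x(Gv)-G\p_xP_\lambda v$ is an average of products of translates of $\p_xG$ and $P_{\sim\lambda}v$. By Lemma \ref{mult} it contributes
\begin{equation}\label{comm}
|I|_\lambda\prod N_i^{-\epsilon}
\end{equation}
times the $F$-norms of the factors. Terms with $\lambda^{9/10}<N_1\ll\lambda$ contribute $\lambda^{1+}N_1^{-1}|I|_\lambda$, which is acceptable because $\theta>1/10$.

Let now $N_1\gtrsim\lambda$. Denote by $K$ the frequency of $v$, and by $M_i$ the decreasing rearrangement of $\lambda,K,N_1,\dots,N_{k-1}$. Then $N_1\sim M_1$ and $\lambda K\lesssim M_1M_3$. Lemma \ref{mult} gives
\begin{equation}\label{high}
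\frac{\lambda K}{M_1M_3}\Big(\frac\lambda K\Big)^{\epsilon}\prod N_i^{-\epsilon}
\end{equation}
times $|I|_\lambda$, or times four $L^4$-norms if $M_4\sim M_1$. In the latter case the first fraction is $O(\lambda/M_1)$. So the sum is acceptable. For pieces of $u_i$ we expand $f(u_i)$, and let $K$ be the largest input frequency. Then \eqref{high} has an additional factor $\lambda/K\sim\lambda/M_1$, so the sum is acceptable also for $\epsilon=0$.

\textbf{Step 2:} \emph{Choice of the gauge.}
Decompose $a_{lo}-\av{a_{lo}}$ into terms $P_NG$ with the zero mode removed. Put $N_4=0$ if $k=4$. There are four cases:
\begin{itemize}
\item[(A)] $N\gtrsim N_3$;
\item[(B)] $N\ll N_3$ and $N_4\sim N_1$;
\item[(C)] $N\ll N_3$, $N_4\ll N_1$ and $N_1N_3\le\lambda$;
\item[(D)] $N\ll N_3$, $N_4\ll N_1$ and $N_1N_3>\lambda$.
\end{itemize}
Let $a_D$ be the sum of the terms (D), and define the real function $\phi=\frac12\p_x^{-1}(a_{lo}-\av{a_{lo}}-a_D)$. Then $w=e^{-i\phi}g$ solves
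\begin{multline}\label{gauge}
(\p_t-i\p_{xx}-\av{a_{lo}}\p_x)w\\
=e^{-i\phi}\big[\mathcal R+a_D\p_xg+(-i\phi_t-\phi_{xx}+i\phi_x^2+i\av{a_{lo}}\phi_x)g\big].
\end{multline}
We claim that the bracket is acceptable. We have $|\phi_x|+|\av{a_{lo}}|\lesssim\lambda^{0+}$, and $\phi_{xx}g$ is bounded as in \eqref{comm}. It remains to treat $\phi_t$ and $a_D$.

In $\phi_t$ we substitute the equation for each factor. The nonlinear terms are $O(\lambda^{0+})$ in $L^\infty$. Indeed, if $N_1\gg N_2$, then $N\sim N_1$ and $\p_x^{-1}$ compensates the derivative. If $N_1\sim N_2$, the product is $O(N_1^{1-2s+})$ in $L^1$, and $\p_x^{-1}P_N$ maps $L^1$ to $L^\infty$ uniformly.

The linear terms have the symbol $\xi^{-1}\sum\xi_i|\xi_i|$, where $\xi=\sum\xi_i$. If $\xi_1,\xi_2$ have opposite signs, write $\xi_1^2-\xi_2^2=(\xi_1-\xi_2)(\xi-\sum_{i\ge3}\xi_i)$. Otherwise $N_1\lesssim\max(N,N_3)$. So the symbol is a finite sum of tensor products of size $N_1\max(N,N_3)/N$. Bernstein's inequality, used as above, gives $\|\phi_t\|_{L^\infty}\lesssim\lambda$.

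In Case (A) the size is $N_1$, and we obtain \eqref{comm}. In Case (B) the $L^1\to L^\infty$ bound shows that the $L^1_IL^\infty_x$-norm is at most $N_1^{2-4s}$ times four normalized $L^4$-norms. Both are acceptable.

In Cases (C) and (D) we have $N_1\sim N_2$ and $|\xi_1+\xi_2+\xi_3|\ll N_1$. After splitting the supports into $O(1)$ intervals, $|\xi_3|$ is therefore separated by $\gtrsim N_1$ from $|\xi_1|$ or $|\xi_2|$, say from $|\xi_2|$. Write $P_N$ as an average of translations. Apply Lemma \ref{bil} to $gP_{N_1}u$ and to $\bar zP_{N_2}uP_{N_3}u$. With $Q=\min(\lambda,N_1N_3)$, the contributions to $\phi_tg$ and to $a_D\p_xg$ are both bounded by
\[
\lambda^{0+}Q\,(N_1N_3)^{-3s/2}\Big(1+\frac{N_1N_3}\lambda\Big)^{1/2}|I|_\lambda^{1/2}|I|_{N_1}^{1/2}
\lesssim\lambda^{0+}Q^\theta|I|_\lambda^{1/2}(|I|^{1/2}+N_1^{-1/2}).
\]
This is $O(\mathcal B)$, since $Q^\theta\le\min(\lambda^\theta,N_1^{1/2})$. The claim follows.

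\textbf{Step 3:} \emph{Conclusion.}
Test \eqref{gauge} with an $L^2$-normalized solution $y$ of the homogeneous equation. The bracket has positive frequency $\sim\lambda$. The projection $z$ of $e^{i\phi}y$ to such frequencies is an admissible test function, by the pointwise bounds for $\phi$ and by \eqref{Bo}. Remove $\av{a_{lo}}\p_x$ by a time dependent translation. For $I=[t',t]$ we get
\[
\|w(t)-e^{i(t-t')\p_{xx}}w(t')\|_{L^2}\lesssim\min(\mathcal B,\lambda^{1+}|I|)\lesssim\lambda^{0+}(\lambda^{\theta''}|I|)^{1/3}.
\]
Moreover $|w|=|g|$, and $P_{>\lambda^2}w$ is smaller than any power of $\lambda$. Lemma \ref{hold} and summation over intervals complete the proof.
\end{proof}

\section{Energy estimates}\label{S5}

\subsection{Estimates for solutions}
\begin{proof}[Proof of Proposition \ref{Psol}]
Let $\mathcal E=\|u\|_{L^\infty_TH^r}$. Proposition \ref{Str} with $s=1/2$ gives
\begin{equation}\label{L6}
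\|P_Nu\|_{L^6_{t,x}}\lesssim N^{-11/24+},\qquad\|P_Nu\|_{L^6_tL^\infty_x}\lesssim N^{-1/4}.
\end{equation}
Also $\|P_Nu\|_{F_N}\lesssim N^{-r+}\mathcal E$, and hence $\|P_Nu\|_{L^4_{t,x}}\lesssim N^{1/8-r+}\mathcal E$.

For an even weight $\mathsf a$, the time derivative of $\sum\mathsf a(\xi)|\hat u(\xi)|^2$ is a $(k+1)$-linear form with symbol $A=\sum\mathsf a(\xi_i)\xi_i$. We use \cite[Lemma 5.5]{KS}, summed over the dyadic weights considered there. It provides $\mathsf a(\xi)\sim|\xi|^{2r}$ such that, for frequencies $M_1\sim M_2\ge\dots\ge M_{k+1}$ with sum zero,
\[
A=b\,\Omega+c,\qquad|b|\lesssim M_1^{2r-1},\qquad|c|\lesssim M_1^{2r-1}M_3M_5,
\]
where each derivative $\p_{\xi_i}$ of $b$ or $c$ gains $M_i^{-1}$. Expanding in Fourier series, we may replace $b,c$ by their sizes, and the factors by translates $g_i$ of the positive or negative frequency parts of $P_{M_i}u$.

For $c$, put $g_1,g_2$ in $L^4$, $g_3,g_4,g_5$ in $L^6$, and the rest in $L^\infty$. This gives
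\[
M_1^{-3/4+}M_3M_5(M_3M_4M_5)^{-11/24}\mathcal E^2\lesssim M_1^{-1/8+}\mathcal E^2.
\]
For $b\,\Omega$, integrate by parts in time. The boundary terms are $O(M_1^{-1+}\mathcal E^2)$. The other terms are
\[
M_1^{2r-1}\iint(\p_t+\HH\p_{xx})g_j\prod_{i\ne j}g_i.
\]

\textbf{Case A:} $M_3\ge M_1^{9/10}$. If $j\ne3$, apply \eqref{L6} to $g_3$, which gives $M_1^{0+}M_3^{-1/4}\mathcal E^2$. If $j=3$, put that factor in $L^2$ and $g_1,g_2$ in $L^4$, which gives $M_1^{-1/4+}\mathcal E^2$.

\textbf{Case B:} $M_3<M_1^{9/10}$. The terms with $j\ge3$ are $O(M_1^{-1/10+}\mathcal E^2)$. Let $a_{lo}=f'(P_{\le M_1^{9/10}}u)$. The commutator formula of Step 1 above and \eqref{L6} yield
\[
\|(\p_t+\HH\p_{xx}-a_{lo}\p_x)g_j\|_{L^1_TL^2}\lesssim M_1^{9/10-r+}\mathcal E,\qquad j=1,2.
\]
(The translations in $g_1,g_2$ are of order $M_1^{-1}$, so their effect on $a_{lo}$ obeys the same bound.) The two remaining terms combine into $\iint a_{lo}\p_x(g_1g_2)\prod_{i\ge3}g_i$. Integration by parts in space again gives $M_1^{-1/10+}\mathcal E^2$.

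Thus frequency $M_1$ contributes $O(M_1^{-1/11}\mathcal E^2)$. It trivially contributes $O(TM_1^2\mathcal E^2)$. Summing the minimum of the two bounds finishes the proof.
\end{proof}

\subsection{Estimates for differences of solutions}
\begin{proof}[Proof of Proposition \ref{Pdiff}]
Let $g$ be a normalized piece of $v$, and pair its equation with $g$. If $N_1\ll\lambda$, commuting and integrating by parts moves the derivative to $G$, and \eqref{comm} applies. If $N_1\gtrsim\lambda$, we use \eqref{high}. When $M_4\sim M_1$, three of the frequencies $K,N_i$ are comparable to $M_1$. Then \eqref{high} is $O(M_1^{-2\epsilon})$, while \eqref{L4} costs $T^{1/2}M_1^{\theta/2+}$. This is summable because $\theta/2<2\epsilon$ for $s>6/11$. Together with the trivial estimate, we find
\[
\|g(t)\|_{L^2}^2-\|g(0)\|_{L^2}^2\lesssim\min(T^{1/2}+\lambda^{-1},T\lambda)\lesssim T^{1/2}.
\]
Take the supremum over $\lambda$ and $t$. This proves the claim for small $T=T(R)$, and we iterate.
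\end{proof}

\section{Linearized equations}\label{S6}

The rest of the paper proves Proposition \ref{Psep}. The notation of Sections \ref{S4} and \ref{S5} is released.

\subsection{Parameters}
Fix $1\gg\kappa_1\gg\kappa_2\gg\kappa_3>0$, then a large $D$, and then a much larger integer $K$, all depending only on $k$. Set $s_0=\frac12+\frac{\kappa_1}{20K}$. Fix a small $m\ne0$. All solutions below have mean $m$, and are so close to $m$ in $L^\infty H^{s_0}$ that $f'''$ and $f^{(4)}$ stay close to their nonzero values at $m$. One step of the iteration depends on a large integer $\mu$ and uses
\[
\nu=\mu^{1/K},\quad\tau=\mu^{-\kappa_3},\quad\Gamma=\mu^{\kappa_2},\quad L\sim\mu^{\kappa_1},\quad\Lambda=\mu^K,\quad\e=\Lambda^{-1/2}.
\]
In the next step $(\nu,\mu)$ is replaced by $(\mu,\Lambda)$.

Exponents denoted by $C$ are independent of $K$ and of the step. In powers of $\tau,\Gamma,L$ they are also independent of the $\kappa_i$. Hence each of $\nu,\tau^{-1},\Gamma,L,\mu,\Lambda$ dominates the $C$-th power of its predecessor. Implicit constants are independent of $\mu$.

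A function is \emph{moderate} if its space-time $C^j$-norm is $O(\mu^{C_j})$ for every $j$. We define $\nu$-, $\Gamma$- and $\Lambda$-moderate likewise. A quantity is \emph{negligible} if it is $O(\mu^{-N})$ for every $N$. By interpolation, a moderate function which is negligible in one Sobolev norm is negligible in all. By Theorem \ref{T2}, a small solution whose datum is a trigonometric polynomial of degree $\le\mu^2$ is $O(\mu^{2j})$ in $H^j$, and hence moderate.

\subsection{Solvability modulo unstable directions}
Let $X$ be the space of real mean-zero elements of $\dot H^{-1/2}(\T)$, and put
\[
\omega(v,\psi)=\int v\,\p_x^{-1}\psi,\qquad\LL_uv=\p_tv+\HH\p_{xx}v-\p_x(f'(u)v).
\]
Then $\frac d{dt}\omega(v,\psi)=\omega(\LL_uv,\psi)+\omega(v,\LL_u\psi)$. Identifying $v$ with its positive frequency part, we regard $X$ as a complex Hilbert space with $\omega=\Im(\cdot,\cdot)$.

Let $\LL$ be a real-linear evolution operator on $[0,T]$, and let $Y$ be a real subspace of dimension at most two. We call $\LL$ \emph{$\GG$-solvable modulo $Y$} if for all $v_0,F$ there is a solution of
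\[
\LL v=F,\quad v(0)\in v_0+Y,\quad\text{with}\quad\sup_t\|v\|\le\GG(\|v_0\|+\|F\|_{L^1}).
\]
Point masses in time are allowed in $F$. At the cost of a constant, $v$ can be chosen to depend linearly on $(v_0,F)$: subtract a bounded projection onto the homogeneous solutions with data in $Y$. We write ``modulo $e$'' if $Y=\R e$ with $e$ a unit vector.

\begin{lem}\label{transfer}
Suppose the propagator of $\LL$ preserves $\omega=\Im(\cdot,\cdot)$ on a complex Hilbert space. Let $\Pi(t)$ be orthogonal projections, and assume:
\begin{itemize}
\item[(a)] $\sup\|\psi\|\le\GG(\|\psi(T)\|+\|\LL\psi\|_{L^1}+\sup\|\Pi\psi\|)$ for all $\psi$;
\item[(b)] for each $t'$ and each unit vector $v'$ in the range of $\Pi(t')$, there is $v$ with $\sup\|v\|\le\GG$ and $\operatorname{dist}(v(0),Y)+\|\LL v-\delta_{t'}v'\|_{L^1}\le(2\GG)^{-1}$.
\end{itemize}
Then $\LL$ is $C\GG^2$-solvable modulo $Y$.
\end{lem}
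\begin{proof}
Integrate $\frac d{dt}\omega(v,\psi)$ to estimate $\Pi\psi(t')$, and insert the result in (a). This gives
\[
\sup\|\psi\|\lesssim\GG^2\big(\|\psi(T)\|+\|\LL\psi\|_{L^1}+\|\omega(\cdot,\psi(0))\|_{Y^*}\big).
\]
The assertion is the dual statement, by the Hahn--Banach theorem.
\end{proof}

A homogeneous solution $E$ \emph{grows with step $\Delta$ on $[0,\ell]$} if
\begin{equation}\label{grow}
\sup_{[0,t-\Delta]}\|E\|\Big/\sup_{[0,t]}\|E\|\quad\text{is negligible for }\Delta\le t\le\ell.
\end{equation}

\begin{rem}\label{compare}
Let $\LL$ be $\GG$-solvable modulo $e$ on $[0,t]$, and let $E$ be the homogeneous solution with datum $e$. Any $v$ with $\operatorname{dist}(v(0),\R e)+\|\LL v\|_{L^1}\le\rho$ is within $\GG\rho$ of a multiple of $E$. Suppose that for every $t\le\ell$ there is such a $v$ with $\GG\rho+\sup_{[0,t-\Delta]}\|v\|\ll\sup_{[0,t]}\|v\|$. Then the ratio in \eqref{grow} is at most $1/2$. By iteration, $E$ grows with step $\Gamma^{1/100}\Delta$.
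\end{rem}

\subsection{From approximate to exact solutions}
Let $\mathbb P$ be the sharp projection to $|\xi|\le\Lambda^2$. If $u_a$ and $u_a+r$ are bounded in $H^{s_0}$ and are $O(\Lambda^{2j})$ in each $H^j$, interpolation gives
\begin{equation}\label{quad}
\|Q(r)\|_X\le\Lambda^C\|r\|_X^{3/2},\qquad Q(r)=\p_x\big(f(u_a+r)-f(u_a)-f'(u_a)r\big),
\end{equation}
with $C$ independent of $D$.

\begin{lem}\label{shadow}
Let $u_a$ be as above and small in $H^{s_0}$. Suppose $\LL_{u_a}$ is $\Lambda^2$-solvable modulo $e=\mathbb Pe$. Suppose that the error of $u_a$ in \eqref{gbo}, and $(1-\mathbb P)u_a(0)$, are at most $\rho\le\Lambda^{-D/2}$ in $X$. Then some exact solution $u$ with $u(0)\in\mathbb Pu_a(0)+\R e$ satisfies $\|u-u_a\|_{L^\infty X}\le\rho':=C\Lambda^2\rho$.
\end{lem}
\begin{proof}
For $|\alpha|\le\rho'$, let $u_a+r_\alpha$ be the solution with datum $\mathbb Pu_a(0)+\alpha e$. Multiply $Q(r_\alpha)(t)$ by a continuous cutoff which equals $1$ when $\sup_{[0,t]}\|r_\alpha\|_X\le\rho'$, and $0$ when this supremum exceeds $2\rho'$. Solve the linear equation for $r_\alpha$ modulo $e$, with this truncated term as a given forcing. By \eqref{quad}, the solution and the coefficient $\alpha'$ of $e$ in its datum are bounded by $\rho'/2$. The continuous map $\alpha\mapsto\alpha'$ has a fixed point. For it, the linear solution equals $r_\alpha$ until $\|r_\alpha\|_X$ reaches $\rho'$, which therefore never happens.
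\end{proof}

\section{Adding high frequency waves}\label{S7}

\subsection{The profile equations}
Let $U$ be a moderate solution on $[0,T]$. We use the \emph{moving frame} $x+\mathsf x(t)$, where $\mathsf x=\int_0^t\av{f'(U)}$. In this frame $f(u)$ becomes $f(u)-\dot{\mathsf x}u$, and we put
\[
a_0=f'(U)-\av{f'(U)},\qquad b=f'''(U),\qquad\phi=\tfrac12\p_x^{-1}a_0+\tfrac14\textstyle\int_0^t\av{a_0^2}.
\]
A \emph{profile} is a smooth real function $\sum_{p,r\in\Z}V_{p,r}(t,x,\sigma)e^{i(p\vartheta-r\varphi)}$, $2\pi$-periodic in $x$ and $\sigma$. It is evaluated at $(\sigma,\vartheta,\varphi)=(\Lambda t,\Lambda x,\Lambda^2t)$. On the modes $p\ne0$ of a moderate profile, $\HH$ acts as $-i\operatorname{sgn}p$, up to an error $O(\Lambda^{-2D})$.

A mode is \emph{characteristic} if $r=p|p|$. Such a mode can be written uniquely as
\[
e^{i\phi\operatorname{sgn}p}\,\big(w_p(t,y)+v_p(t,y,\sigma)\big)e^{i(p\vartheta-p|p|\varphi)},\qquad y=x-2|p|\sigma,
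\]
with $v_p$ of mean zero in $\sigma$. For $p>0$, the operator $\LL_U$ acts on $w_p+v_p$ as
\[
\Lambda\p_\sigma+\p_t-i\p_{yy}+(i\phi_t-\tfrac12\p_xa_0-\tfrac i4a_0^2)(t,y+2p\sigma).
\]
The last coefficient has mean zero in $\sigma$. On noncharacteristic modes the leading part of $\LL_U$ is $i\Lambda^2(p|p|-r)$. We seek
\[
u=U+\iota Z,\qquad\iota Z=\e\mathcal W+\e^2w_0+\e^3\mathcal V.
\]
Here $\mathcal W$ contains the $w_p$ with $p\ne0$, and $\mathcal V$ contains all the $v_p$ and the noncharacteristic modes. The letter $Z$ denotes the collection of unknowns. After evaluation we project $\iota Z$ to $0<|\xi|\le\Lambda^2$, with error $O(\Lambda^{-2D})$.

The sum of two characteristic frequencies with $p\ne0$ is characteristic only if it vanishes. The sum of three has $p\ne0$ and is characteristic only if two of them cancel. Hence Taylor expansion of $f$ turns \eqref{gbo} into
\begin{equation}\label{prof}
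\begin{aligned}
(p|p|-r)\mathcal V_{p,r}&=O(\e)\quad(r\ne p|p|),\qquad\p_\sigma v_p=G_p(w,w_0)+O(\e),\\
\LL_Uw_0&=\p_xf''(U)\sum_{p>0}\av{|w_p|^2}+O(\e),\\
\p_tw_p-i\p_{yy}w_p&=ip\Big(\Theta_p+\tfrac12\av b|w_p|^2+\sum_{0<p'\ne p}K_{pp'}|w_{p'}|^2\Big)w_p+O(\e),
\end{aligned}
\end{equation}
where $p>0$ in the last line. The $G_p$ and the remainders are polynomial in $\e$, $Z$ and derivatives of $Z$, with moderate coefficients. Further, $\Theta_p=\av{f''(U)w_0}+\av b\sum_{0<p'\ne p}\av{|w_{p'}|^2}$. Averaging $b(y+2p\sigma)\varrho(y+2(p-p')\sigma)$ in $\sigma$ produces the operators
\[
K_{pp'}\varrho=\sum_{pj=p'j'\ne0}\hat b(t,j-j')\hat\varrho(j')e^{ijy},\qquad\hat\varrho(j)=\av{\varrho e^{-ijy}}.
\]
The real function $\Theta_p(t)$ is removed by the phase $\exp(ip\int_0^t\Theta_p)$. At $\e=0$ this leaves the closed \emph{envelope system}
\begin{equation}\label{ES}
\p_tw_p-i\p_{yy}w_p=ip\Big(\tfrac12\av b|w_p|^2+\sum_{p'\ne p}K_{pp'}|w_{p'}|^2\Big)w_p,
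\end{equation}
which conserves each $\|w_p\|_{L^2}$. We consider it for at most three \emph{carriers} $0<p\le\mu^3$; the other $w_p$ vanish at leading order. For moderate $Z,Z'$ we have $\|\iota Z\|_X\le\e^2\mu^C$ and
\begin{equation}\label{omega}
\omega(\iota Z,\iota Z')=\e^4\big(\omega(w_0,w_0')+\omega_*(w,w')+O(\e\mu^C)\big),
\end{equation}
where $\omega_*(w,w')=\sum_{p>0}\frac2p\Im\int\bar w_pw_p'$.

\begin{lem}[Regularity]\label{reg}
Let data and forcing be moderate. A solution is moderate if it is bounded by $\mu^C$ in $X$ for $\LL_U$, in $H^1$ for \eqref{ES}, or in $L^2$ for the linearization of \eqref{ES} at a moderate solution.
\end{lem}
\begin{proof}
For $\LL_U$ and for the two envelope equations use, respectively,
\begin{gather*}
\|\p^jv\|_{L^2}^2-(j+\tfrac12)\int a_0\,\p^{j-1}v\,\HH\p^jv,\\
\sum_p\Big(\|\p^jv_p\|_{L^2}^2-\tfrac12p\av b\Re\int\bar w_p^2(\p^{j-1}v_p)^2\Big),
\end{gather*}
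where $v$ is the unknown. The correction cancels the terms quadratic in $\p^jv$ in the time derivative. The $K_{pp'}$ are smoothing, because $b$ is moderate and $|j|,|j'|\le\mu^3|j-j'|$ in their definition. Once $H^{j-1}$ is controlled, the derivative is $O(\mu^{C_j}(1+\|v\|_{H^j})^{3/2})$. Induct on $j$, and obtain time derivatives from the equation.
\end{proof}

\begin{prop}\label{lift}
Let $w$ be a moderate solution of \eqref{ES} with $\sum p\|w_p\|_{L^2}^2\ll1$. Suppose that $\LL_U$ is $\mu^C$-solvable modulo $Y_0$, and that the linearization of \eqref{ES} at $w$ is $\mu^C$-solvable in $L^2$ modulo $Y_1$. Let each $Y_i$ be zero or spanned by a moderate unit vector.
\begin{enumerate}
\item There is a moderate $Z$ with leading envelope $w$ such that $u_a=U+\iota Z$ solves \eqref{gbo} up to $O(\Lambda^{-D})$ in $X$.
\item Every moderate solution of the linearization of \eqref{ES} with datum in $Y_1$ is the leading envelope of a moderate $Z'$ with $\LL_{u_a}\iota Z'=O(\Lambda^{-D})$ and $\iota Z'(0)\in Y_0+\iota Y_1+O(\Lambda^{-D})$.
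\item If $u$ is bounded in $H^{s_0}$ and $\|u-u_a\|_{L^\infty H^3}\le\Lambda^{-D/4}$, then $\LL_u$ is $\mu^C$-solvable modulo $Y_0+\iota Y_1$.
\end{enumerate}
Parts (2) and (3) also hold on subintervals and backward in time, with any $Y_i$ for which the hypotheses hold there.
\end{prop}

\begin{proof}
At $\e=0$, the system \eqref{prof} and its linearization are triangular. One solves successively for the carriers, for $w_0$, for the phases, and for $\mathcal V$. The other $w_p$ obey decoupled linear Schr\"odinger equations with real potentials, whose $H^j$-bounds are polynomial in $\mu$ and $p$. By Lemma \ref{reg}, the linearization therefore has a right inverse on moderate functions. So \eqref{prof} and its linearization can be solved in powers of $\e$, and we stop at order $3D$. At $t=0$ the profile is evaluated at $\sigma=\varphi=0$. The data of $w_p,w_0$ at each order can thus be chosen, modulo $Y_1,Y_0$, to cancel the contribution of the lower orders of $\mathcal V$. This proves (1) and (2).

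For (3) we apply Lemma \ref{transfer}. Let $\Pi$ project to the frequencies within $M=\mu^C$ of $0$ or of $\pm p\Lambda$, $p$ a carrier. If $v'$ is a unit vector in its range, then $\e^2v'$ is the value at time $t'$ of $\e\mathcal W+\e^2w_0$ for some moderate $w_p,w_0$. Solve the linearized profile equations with this jump at leading order. The jumps of $\mathcal V$ are smaller in $X$ by a factor $\e\mu^C$. This gives (b). Condition (a) is the next lemma.
\end{proof}

\subsection{Energy estimate for the linearized equation}
\begin{lem}
For a suitable $M=\mu^C$, condition (a) of Lemma \ref{transfer} holds for $\LL_u$ with $\GG=\mu^C$.
\end{lem}
\begin{proof}
In this proof the exponents $C$ do not depend on $M$. Let $F=\LL_u\psi$, $\mathfrak m=\sup\|\psi\|_X$, and $\mathfrak p=\sup\|\Pi\psi\|_X+\|F\|_{L^1X}$. With $\psi_+$ the positive frequency part and $a=f'(u)-\dot{\mathsf x}$,
\[
\frac d{dt}\|\psi\|_X^2=4\Im\int a\psi_+^2+2\Re(\psi,F)_X.
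\]
Call a term harmless if its time integral is $O(\mu^C(M^{-1/2}\mathfrak m^2+\mathfrak m\mathfrak p+\mathfrak p^2))$. Let $\mathcal W_0$ be the leading part of $\mathcal W$, and write
\[
a=a_0+\e a_1+\e^2a_2+a_3,\qquad a_1=f''(U)\mathcal W,\qquad a_2=f''(U)w_0+\tfrac12b\mathcal W_0^2.
\]
Here $\sum(1+|\xi|)|\hat a_3(\xi)|\le\e\mu^C$. The frequencies $\xi_1,\xi_2$ of $\psi_+^2$ are positive, so $\sqrt{\xi_1\xi_2}\le\xi_1+\xi_2$. Therefore $a_3$ and $a_0$ are harmless.

Expand the profiles $a_1,a_2$ into Fourier modes $c(t)e^{-i(\xi x-\eta t)}$, and let $\mathfrak n\ge1$ be the size of the multi-index. Then $\xi=p\Lambda+O(\mathfrak n)$, $\eta=r\Lambda^2+O(\mathfrak n\Lambda)$, and powers of $\mathfrak n$ can be summed at the cost of $\mu^C$. For $\xi_1+\xi_2=\xi$, put $\Omega=\xi_1|\xi_1|+\xi_2|\xi_2|-\eta$. Multiplication by $a$ is bounded on $H^{-1/2}$, so
\begin{equation}\label{modul}
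\|P_{\le N}(\p_t+\HH\p_{xx})\psi\|_X\lesssim N\|\psi\|_X+\|F\|_X.
\end{equation}
Consider any set of pairs with $|\xi_i|\le(\mu\mathfrak n)^C\Lambda$, and an interval with $|I|\ge\Lambda^{-1}$. Integrate by parts in time where $|\Omega|\ge\Lambda$, and use Cauchy--Schwarz. The contribution of this set is at most
\begin{equation}\label{ibp}
(\mu\mathfrak n)^C\|c\|_{C^1}\sup\frac{|\xi_1\xi_2|^{1/2}}{1+|\Omega|/\Lambda}\,\big(|I|\mathfrak m+\|F\|_{L^1_IX}\big)\mathfrak m.
\end{equation}

\textbf{Case A:} the term $a_1$. Let $N=\min|\xi_i|$. The mode is characteristic, so $|\Omega|\gtrsim\Lambda N$ unless $N\lesssim\mathfrak n^C$. Hence $\e$ times the supremum in \eqref{ibp} is $O((\mu\mathfrak n)^CN^{-1/2})$, whatever the signs of the $\xi_i$. The part with $N>M$ is harmless. The part with $N\le M$ is directly bounded by $\mu^CM^{1/2}\mathfrak m\mathfrak p$, which will suffice.

\textbf{Case B:} the term $a_2$. Terms containing $\Pi\psi$ are harmless, since $\e^2\sqrt{\xi_1\xi_2}\lesssim\mathfrak n$. So are the modes with $p=0$. Let $p,p'$ be distinct carriers. The difference of their modes has $|\Omega|\gtrsim\Lambda^2$, up to $O(\mathfrak n^C\Lambda)$. For their sum,
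\[
\Omega=2(\xi_1-p\Lambda)(\xi_1-p'\Lambda)+O(\mathfrak n^C\Lambda),
\]
and the product is $\gtrsim M\Lambda$ off the range of $\Pi$. Both are harmless by \eqref{ibp}. The same formula with $p=p'$ disposes of $|\xi_i-p\Lambda|\ge\Lambda/8$. What remains is bounded by
\begin{equation}\label{rest}
C\e^2\sum_p\iint|w_p(t,x-2p\Lambda t)|^2|Q_p\psi|^2,
\end{equation}
where $Q_p$ is a smooth cutoff to $M/2\le|\xi-p\Lambda|\le\Lambda/4$, equal to $1$ on $M\le|\xi-p\Lambda|\le\Lambda/8$.

Put $g=\e Q_p(e^{-i\phi}\psi)$. Then $\|g\|_{L^2}\lesssim p^{1/2}\mathfrak m$, and $\e Q_p\psi=e^{i\phi}g+O(\mu^CM^{-1}\mathfrak m)$ in $L^2$. The gauge removes $a_0\p_x$, so that
\[
(\p_t-i\p_{xx})g=\e Q_pe^{-i\phi}\big(\p_x((a-a_0)\psi)+F\big)+O_{L^2}(\mu^C\mathfrak m).
\]
Test this with a free solution. The resulting test function satisfies \eqref{modul} up to a factor $\mu^C$, so \eqref{ibp} and Case A apply to $a_1$. The terms $a_2,a_3$ are estimated directly. Thus, on intervals of length $|I|=M^{-1/2}$, $g$ is free up to $O(\mu^C(|I|\mathfrak m+\|F\|_{L^1X}))$. We may also freeze the slow time in $w_p$ on $I$.

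For free $g$, the mode $j$ of $|w_p|^2$ with $0<|j|\le M/2$ produces phases $j(\xi+\xi'-2p\Lambda)t$, where $\xi-\xi'=\pm j$. Their frequency is at least $M$. The modes $|j|>M/2$ have total size $O(\mu^C/M)$. So, up to harmless terms, only $j=0$ contributes, and \eqref{rest} is at most $C\mathfrak m^2\sum p\|w_p\|_{L^2}^2\ll\mathfrak m^2$. Choosing $M$ to be a large power of $\mu$ completes the proof.
\end{proof}

\section{An unstable solution of the envelope system}\label{S8}

\subsection{Assumptions on the background}
Let $\zeta=\nu^{-\kappa_1/3}$ and $\ell=\nu^{-2\kappa_3}$. These are the sizes of $L^{-1/3}$ and $\tau^2$ in the previous step.

\begin{itemize}
\item[(B1)] There are integers $l_1$ and $l_2=l_1+1$ in $[\mu,\mu\nu^C]$, integers $n_1,n_2$, and $\mathfrak a\ge\mu^{-1/2}\nu^{-C}$ such that
\[
\hat b(t,-l_i)=\mathfrak ae^{in_it}\big(B_i+\p_tR_i+O(\mu^{-1/3})\big),\qquad\av b=\gamma+O(\mu^{-1/3}).
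\]
Here $B_i(t),\gamma(t)$ are $\nu$-moderate, $R_i=O(\mu^{-1/3})$, $\zeta^{1/100}\le|B_1|\le\zeta^{-1/100}$, and $B_2/B_1$ is within $\zeta$ of a constant of modulus one.
\item[(B2)] There is a moderate $\psi$ supported in $t\le\ell/4$, with $\LL_U\psi$ negligible and $\|\psi\|_X\le\mu^{-1}\nu^C$, such that the following holds for
\[
\delta b=f^{(4)}(U)\psi+\p_xb\int_t^T\av{f''(U)\psi}.
\]
The coefficients $\widehat{\delta b}(t,-l_i)$ have the expansion in (B1), with $\nu$-moderate $\delta B_i$ supported in $t\le\ell/4$ and with $\delta R_i=O(\mu^{-1/3})$. Moreover,
\[
|\delta(B_2/B_1)|\le\zeta,\qquad\delta\log|B_1|\ge1_{[0,\zeta^{1/10}]}-\zeta.
\]
\end{itemize}
Here $\delta$ denotes first variations. Thus $\delta b$ is the variation of $b$ in the direction $\psi$, when the moving frame is varied with its position at time $T$ fixed. Note that $|\gamma|\sim1$, $|\hat b(l)|\lesssim|l|^{-1/2}$, and $\|\delta b\|_{H^{-1/2}}\le\mu^{-1}\nu^C$.

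\begin{prop}\label{env}
Assume (B1). After moving the time origin forward by $O(\zeta)$, with the frame unchanged, there is a moderate solution $w$ of \eqref{ES} on $[0,T]$ with three carriers $p_0,p_1,p_2$ and $\sum p\|w_p\|_{L^2}^2\le L^{-1/2}$, such that:
\begin{enumerate}
\item The linearization is $\mu^C$-solvable on every $[0,t']$ modulo a fixed moderate vector $\mathsf e$. The multiple of $\mathsf e$ can be chosen independently of the forcing after time $10\tau$. On $[0,L^{-1/7}]$ it is $\mu^C$-solvable modulo $\{0\}$.
\item The homogeneous solutions $\sE$ with data in $\R\mathsf e$ grow with step $\Gamma^{-1/8}$ on $[0,\tau^2]$. On this interval, solvability and growth also hold with time reversed; call the corresponding solutions $\sE^-$.
\item There are integers $j,v$ of size at most $\mu^3$ for which $\beta_i=\hat w_{p_0}(t,j+i)$ satisfy
\[
|\beta_1(0)|\ge\mu^{-C},\quad\tau\le|\beta_1(t)/\beta_1(0)|\lesssim1,\quad\beta_2/\beta_1=e^{-2ivt}(1+O(L^{-3/8})).
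\]
Along some moderate $\sE^-$, the variation of $\beta_2/\beta_1$ is $O(L^{-3/8})$, and that of $\log|\beta_1|$ is at least $1_{[0,\Gamma^{-2}]}-O(L^{-3/8})$.
\item If (B2) holds, there are a moderate $\sE$, and a moderate solution $\delta w$ of \eqref{ES} differentiated in the direction $\delta b$, with $|\omega_*(\sE,\delta w)(T)|\ge\mu^{-C}$.
\end{enumerate}
The time shift and $w(0)$ depend only on the functions in (B1), (B2) for $t\le\ell/3$.
\end{prop}

The proof takes up the rest of this section.

\subsection{Creating a periodic potential}
Choose a prime $L\in[\mu^{\kappa_1},2\mu^{\kappa_1}]$ not dividing $l_1l_2$. Then $L$ and $q_i=l_i+L$ are pairwise coprime. Take
\[
p_0=q_1q_2,\qquad p_1=Lq_2,\qquad p_2=Lq_1.
\]
For $i=1,2$ we have $K_{p_0p_i}\varrho=\sum_{n\ne0}\hat b(-nl_i)\hat\varrho(nq_i)e^{inLy}$, and the potentials $K_{p_ip'}\varrho$ are functions of $q_iy$. By the Chinese remainder theorem there are integers $v,m_i,d_i$ with $|v|\le p_0$ and
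\[
n_i-q_i^2-2m_iq_i=d_i-2Lv,\qquad d_1\in\{0,1\},\quad d_2-d_1\in\{2,3\}.
\]
Let $\mathcal C=e^{i(d_2-d_1)t}B_2/B_1$. Move the time origin to the first minimum point of $\arg\mathcal C(t)-t$, which is $O(\zeta)$. As $T\le1/4$, we then have
\begin{equation}\label{dist}
\mathsf d(t):=|\mathcal C(t)/\mathcal C(0)-e^{-i\tau}|\ge\sin(\tau+t),\qquad\mathsf d(t)\le\tau+\nu^Ct.
\end{equation}

For $i=1,2$ we seek $w_{p_i}=\varkappa e^{im_iy}g_i(t,q_iy)$ close to the free wave with $g_i(0,x)=1+c_ie^{ix}$. We take $c_1=-e^{-i\tau}$, $c_2=1/\mathcal C(0)$ and $p_0\varkappa^2\mathfrak a=L^2\mathcal A$, where $\mathcal A\le\tau^{-2}$ is fixed below. In the variable $Y=L(y-2vt)\in\R/2\pi L\Z$, these free waves exert on $w_{p_0}$ the potential
\[
2L^2\Re(Ae^{iY})+\p_t\mathcal R+O(\mu^{-1/4}),\qquad A=\mathcal A\sum_ic_iB_ie^{id_it},\quad|A|=\mathcal A|B_1|\mathsf d.
\]
Here $\mathcal R=O(\mu^{-1/4})$ is a real combination of $e^{\pm iY}$. Write
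\[
w_{p_0}=(\Gamma/p_0)^{1/2}\exp\Big(i(vy-v^2t)+i\mathcal R-iL^2\int_0^tE_0\Big)\,W(t,Y),
\]
with $E_0$ as in Lemma \ref{band}. Up to small potentials, the equation for $W$ is
\begin{equation}\label{lat}
\p_tW=-iL^2(\sH+\sH_1)W+\tfrac i2\Gamma\gamma|W|^2W,\qquad\sH=-\p_Y^2-2\Re(Ae^{iY})-E_0.
\end{equation}
The operator $\sH_1=e^{-i\mathcal R}\sH e^{i\mathcal R}-\sH$ is symmetric and of first order, with coefficients $O(\mu^{-1/4})$.

We record the sizes of the omitted terms in $H^1$, in the rescaled variables. A change of $g_i$ by $\rho$ changes the potential acting on $W$ by $O(L^4\rho)$. The potentials acting on $g_i$ are $O(\mu^{-1/2}L^C)$. Those among them which involve $W$ are $O(\mu^{-1}L^C)$, because $p_i/p_0\le L/\mu$.

\subsection{The lowest band}
Let $h=|A|^{1/2}$, $Y_0=-\arg A$, and $(\mathsf Sz)_n=z_{n+1}+z_{n-1}$ on $\ell^2(\Z/L\Z)$.

\begin{lem}\label{band}
For large $h$ there are $E_0(h)$, $\mathsf j(h)\sim h^{3/2}e^{-8h}$, and an isometry $\II$ from $\ell^2$ onto the span of the lowest $L$ eigenfunctions of $\sH$, such that $\sH\ge1$ on the orthogonal complement and
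\[
\II^*\sH\II=-\mathsf j\mathsf S+O(e^{-15h}),\qquad\II z=\sum_nz_n\chi_h(Y-Y_0-2\pi n)+O_{H^j}(e^{-3.8h}\|z\|).
\]
Here $\chi_h\ge0$ is even, $L^2$-normalized and supported in $(-\pi,\pi)$, and $\int\chi_h\sim h^{-1/4}$. The function $c(h)=\int\chi_h^4$ satisfies $c\sim hc'\sim h^{1/2}$. The error bounds persist under differentiation in $h$ and $Y_0$, and $|\p_h^n\mathsf j|\lesssim_{n,\eta}\mathsf j^{1-\eta}$ for all $\eta>0$.
\end{lem}
\begin{proof}
The lowest band of the Mathieu operator $-\p_Y^2-2h^2\cos Y$ has width $\sim h^{3/2}e^{-8h}$, and is followed by a gap $\sim h$ \cite[28.8.1--2]{DLMF}. On our circle the eigenvalues solve $\mathcal D(E)=2\cos(2\pi n/L)$. The Hill discriminant $\mathcal D$ is entire of order $1/2$, with one zero in each band \cite{MW}. Let $E_0$ be its first zero and $\mathsf j=-1/\mathcal D'(E_0)$. Hadamard's product gives $\mathcal D(E)=-\mathsf j^{-1}(E-E_0)(1+O(h^C|E-E_0|))$ on the band. This yields the first formula for any $\II$ commuting with lattice translations.

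Let $\chi_h$ be the $2\pi$-periodic ground state, cut off close to $\pm\pi$ and normalized. The Agmon distance from $0$ to $\pi$ is $4h$, so $\chi_h$ is a quasimode with error $O(e^{-3.9h})$; see \cite{He}. Project its translates to the band and orthonormalize symmetrically to define $\II$. The complete harmonic approximation \cite{He} gives asymptotic expansions of $\int\chi_h$ and $c$. Because of the gap, all $h$-derivatives are polynomially bounded. The differentiated statements follow by interpolation.
\end{proof}

Put $J=L^2\mathsf j(h)$ and $G=\frac12\Gamma\gamma c(h)$. Choose $\mathcal A$ so that $J(0)=\Gamma^{-2/3}$; then $h(0)\sim\log L$. By \eqref{dist} and (B1),
\begin{equation}\label{JG}
\begin{gathered}
0<J\lesssim\Gamma^{-2/3},\qquad J\sim\Gamma^{-2/3}\text{ on }[0,\tau^2],\qquad J\le L^{-3}\text{ for }t\ge10\tau,\\
\Gamma\lesssim|G|\le\nu^C\Gamma(\mathsf d/\tau)^{1/4},\qquad|\p_h^nJ|\lesssim\nu J+L^{-2}.
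\end{gathered}
\end{equation}
The functions $A,J,G$ are $\Gamma$-moderate, and $e^{-4h}\lesssim L^{-1}$. The translates of $\chi_h$ are real and disjointly supported, so $\II^*\p_t\II=O(L^{-9/10})$. Substituting $W=\II z$ in \eqref{lat} and applying $\II^*$ therefore gives, up to $O(L^{-9/10})$,
\begin{equation}\label{dnls}
\dot z_n=iJ(\mathsf Sz)_n+iG|z_n|^2z_n.
\end{equation}

\subsection{The discrete equation}
Let $\varsigma=\operatorname{sgn}G$. Take the data $z_0=e^{-i\rho/2}$, $z_1=\varsigma e^{i\rho/2}$, and $z_n=0$ otherwise, where $\rho\ge0$. Put
\[
\theta=\arg(\varsigma z_1/z_0),\qquad I=\varsigma(|z_1|^2-|z_0|^2),\qquad z^\circ=(z_ne^{-i\arg z_0})_{n\ne0,1}.
\]
For $\rho=0$, the symmetry $z_{1-n}=\varsigma z_n$ gives $\theta=I=0$. We work under the bootstrap assumption $|\theta|+|I|\le\tau^{1/8}$. The estimates for $z^\circ$ and its variations hold in $\ell^2$, and also in $\ell^1$ with weight $1+|n|$, $|n|\le L/2$.

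The outer sites are forced by $Jz_0$ and $Jz_1$. For $n=0,1$, substitute $z_n=(\dot z_n-iJ(\mathsf Sz)_n)/(iG|z_n|^2)$ and integrate by parts in time. Gronwall's inequality gives $\|z^\circ\|\lesssim\Gamma^{-3/2}$. Next,
\[
\dot\theta=|G|I+J\,O(|I|+\|z^\circ\|),\qquad\dot I=4J|z_0z_1|\sin\theta+J\,O(\|z^\circ\|),
\]
with smooth remainders. So variations $(\theta',I',\xi)$ of $(\theta,I,z^\circ)$ at fixed mass satisfy
\begin{equation}\label{lin}
\begin{aligned}
\dot\theta'&=|G|I'+J\,O(|\theta'|+|I'|+\|\xi\|),\\
\dot I'&=(4+o(1))J\theta'+J\,O(|I'|+\|\xi\|),\\
\big|\tfrac d{dt}\|\xi\|\big|&\lesssim J|\theta'|+\Gamma^{-1/3}(|I'|+\|\xi\|).
\end{aligned}
\end{equation}
Variations of the mass and of $\arg z_0$ are found by integration, at the cost of $\Gamma^C$.

\emph{Growth.} For the data $(1,0,0)$, which correspond to $\p_\rho z$, a continuity argument in \eqref{lin} gives
\begin{equation}\label{cone}
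\theta'\sim1+\int_0^t|G|I',\qquad\dot I'\sim J\theta',\qquad\|\xi\|\lesssim I'\lesssim\Gamma^{-2/3}\theta'.
\end{equation}
By \eqref{JG}, $\theta'$ increases at an exponential rate $\gtrsim\Gamma^{1/6}$ on $[0,\tau^2]$. So $\p_\rho z$ grows there with step $\Gamma^{-1/7}$. After time $10\tau$ it increases by a factor at most $\Gamma^C$. The same argument applies backward from $t=\tau^2$.

Integrating \eqref{cone} in $\rho$ yields $\theta\sim\rho+\int_0^t|G|I$ and $\dot I\sim J\theta$. We may therefore use $I_*=I(10\tau)\in[0,\tau^{1/2}\Gamma^{-1}]$ as the parameter. In this range $\rho$ is negligible and $\theta\le\nu^C\tau^{1/4}$, which closes the bootstrap.

\emph{Solvability.} Consider the inhomogeneous linearized equation on $[0,t']$. Let $\mathfrak f$ be the size of the forcing and of the data other than $\theta'(0)$, and let $\mathfrak m=\sup|\theta'|$. By \eqref{lin}, $|I'|+\|\xi\|\le o(\mathfrak m)+\Gamma^C\mathfrak f$. Let $\check I$ be $I'$ minus its datum and the primitive of its forcing. Let $\check\theta$ be $\theta'$ minus the primitive of all terms in its equation other than $|G|\check I$. Then
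\[
\p_t\check\theta=|G|\check I,\qquad\p_t\check I=4J(\check\theta+g),\qquad\check I(0)=0,
\]
where $|g|+|\theta'-\check\theta|\le o(\mathfrak m)+\Gamma^C\mathfrak f$. If $\check I(t')=0$, the maximum principle gives $\sup|\check\theta|\le\sup|g|$, and so $\mathfrak m\le\Gamma^C\mathfrak f$. This estimate also shows that exactly one value of $\theta'(0)$ achieves $\check I(t')=0$. Hence the linearization of \eqref{dnls} is $\Gamma^C$-solvable modulo $\p_\rho z(0)$. Again the argument can be reversed in time.

\emph{Response to the background.} Without (B2), take $I_*=0$. Otherwise let $\delta J,\delta G$ be the variations induced by $\delta B_i$, and set
\[
S(I_*)=\int_0^T\Big(\tfrac12\delta J\,(z,\mathsf Sz)+\tfrac14\delta G\sum_n|z_n|^4\Big)dt.
\]
Let $\delta z$ be a $\Gamma$-moderate solution of the correspondingly differentiated equation \eqref{dnls}. Since \eqref{dnls} is Hamiltonian and $\p_{I_*}z(0)$ is negligible,
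\begin{equation}\label{Sprime}
\Im(\p_{I_*}z,\delta z)(T)=S'(I_*)+\text{negligible}.
\end{equation}
We have
\[
\sum|z_n|^4=2+\tfrac12I^2+O(\Gamma^{-3}),\qquad(z,\mathsf Sz)=2\varsigma+O(\theta^2+\Gamma^{-3/2}).
\]
Take $I_*=\tau^{1/2}\Gamma^{-1}$. On $[0,10\tau]$ we have $|\delta h|\le\nu^C/\tau$ and $\int J\theta^2\lesssim\theta(10\tau)I_*\le\nu^C\tau\Gamma I_*^2$. So this interval contributes $O(\nu^C\Gamma I_*^2)$ to $S(I_*)-S(0)$. At later times $I=I_*+O(L^{-3})$ and $\delta J=O(L^{-1})$. Moreover,
\[
\delta\log|G|=\frac{hc'}{2c}\big(\delta\log|B_1|+O(\zeta/\mathsf d)\big),\qquad|G|\sim|G(0)|\Big(\frac{\mathsf d\,|B_1|}{\tau|B_1(0)|}\Big)^{1/4}.
\]
By (B2) and \eqref{dist},
\[
\int_{10\tau}^T\delta|G|\,dt\gtrsim|G(0)|\tau^{-1/4}\big(\zeta^{1/8+1/200}-C\zeta^{1-1/200}\big)\ge\nu^{-1}\tau^{-1/4}\Gamma.
\]
This term dominates, so $|S(I_*)-S(0)|\ge\Gamma I_*^2$. By the mean value theorem we can fix a parameter in our range for which
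\begin{equation}\label{kick}
|S'|\ge\tau^{1/2}.
\end{equation}

\subsection{Proof of Proposition \ref{env}}
\textbf{Step 1:} \emph{Approximate solutions of \eqref{lat}.}
Let $P_\perp=1-\II\II^*$. A $\Gamma$-moderate error in the range of $P_\perp$ is removed by adding $L^{-2}\sH^{-1}$ applied to a multiple of it. An error in the band is removed by solving the linearization of \eqref{dnls}. Together these operations gain a factor $L^{-9/10}$. Repeating them, we obtain a $\Gamma$-moderate $W_a=\II z+O(L^{-9/10})$ which solves \eqref{lat} up to $O(L^{-9})$ in $H^1$. The same procedure lifts solutions of the linearized discrete equation, with or without a jump.

The construction is smooth in a parameter. Replace $A$ by $A+\epsilon\,\delta A$, $|\epsilon|\le\Gamma^{-C}$, and continue $z$ by the implicit function theorem. Differentiation in $\epsilon$ gives $\delta W_a=\II\delta z+(\delta\II)z+O(L^{-9/10})$, which solves the differentiated equation up to $O(L^{-8})$.

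\textbf{Step 2:} \emph{Solvability at $W_a$.}
Apply Lemma \ref{transfer} in $L^2$ with $\Pi=\II\II^*$. Step 1 gives (b). For (a), let $r$ solve the linearized equation with forcing $F$. Then
\[
\tfrac d{dt}\|r\|^2=\Gamma\gamma\Im\int\bar W_a^2r^2+2\Re(r,F).
\]
Only the part with two factors $P_\perp r$ needs attention. The quadratic form
\[
\mathcal Q(r)=\int_0^\infty\!\!\int\bar W_a^2(e^{-s\sH}P_\perp r)^2\,dY\,ds
\]
is $O(\Gamma^C\|r\|^2)$, and
\[
\tfrac d{dt}\mathcal Q(r)=-iL^2\int\bar W_a^2(P_\perp r)^2+O(\Gamma^C\|r\|(\|r\|+\|F\|)).
\]
Here the derivative in $\sH_1$ is absorbed by $e^{-s\sH}$. This gains $L^{-2}$ and proves (a). So the linearization is $\Gamma^C$-solvable in $L^2$ modulo $\II\p_\rho z(0)$. The same holds in $H^1$, because the derivative of
\[
(\sH r,r)-\tfrac12L^{-2}\Gamma\gamma\int\big(2|W_a|^2|r|^2+\Re\bar W_a^2r^2\big)
\]
is bounded by $\Gamma^C(\|r\|_{L^2}^2+\|r\|_{H^1}\|F\|_{H^1})+L^{-1}\|r\|_{H^1}^2$.

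By Remark \ref{compare}, the unstable solution increases by at most $\Gamma^C$ after time $10\tau$. Hence, here and in Step 1, we may choose its coefficient from the problem on $[0,10\tau]$ alone. This gives the last assertion of the proposition.

\textbf{Step 3:} \emph{The exact solution.}
Use the unknowns $W-W_a$ and $L^{20}(g_i-g_i^{\rm free})$ in $C_tH^1$. By the size estimates after \eqref{lat}, all coupling terms are $O(L^{-10})$, with Lipschitz constants of the same size. The contraction principle gives an exact solution of \eqref{ES} for which these unknowns are $O(L^{-8})$. It is moderate by Lemma \ref{reg}, and $\sum p\|w_p\|^2\lesssim\Gamma/L$.

Solvability persists by a Neumann series. Perturbations of $w_{p_i}$ with frequencies not congruent to $m_i$ modulo $q_i$ do not act on the other carriers, and stay bounded in $L^2$. On $[0,L^{-1/7}]$, Gronwall's inequality with rate $\Gamma^C$ suffices. This proves (1). Part (2) follows from Remark \ref{compare}, applied to the lifts of the discrete growing solutions. That remark also shows that $\sE$ and $\sE^-$ equal these lifts up to a relative error $O(L^{-8/9})$.

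\textbf{Step 4:} \emph{Proof of (3).}
Let $j'=L/4+O(1)$. Up to a constant and a phase independent of $j'$, the coefficient $\hat w_{p_0}(t,v+j')$ equals
\[
e^{-2ivj't}\Big(\int\chi_h(Y)\cos(Y/4)\,dY\ \sum_{|n|\le L/2}(-i)^nz_n+O(L^{-7/18})\Big).
\]
The same formula holds for variations along $\sE^-$. Now $|z_0-iz_1|^2=|z_0|^2+|z_1|^2+2\varsigma|z_0z_1|\sin\theta$. By the backward version of \eqref{cone}, the variation of $\log|\sum(-i)^nz_n|$ is $(\frac12+o(1))\varsigma\theta'$. It has a fixed sign, and is comparable to its initial value on $[0,\Gamma^{-2}]$. Normalizing $\sE^-$ gives (3).

\textbf{Step 5:} \emph{Proof of (4).}
Let $\sE$ correspond to $\p_{I_*}z$. Take $\delta W_a$, the induced variation of the phase factor in $w_{p_0}$, and $\delta g_i=0$. They solve the differentiated system \eqref{ES} up to $O(L^{-2})$ in $L^2$, in the normalization of Step 3. Correct them to an exact solution $\delta w$, which is moderate by Lemma \ref{reg}.

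The variation of the time dependent phase pairs with $\sE$ to a multiple of the variation of mass along $\sE$. The latter is conserved, and hence negligible. Also $\II^*\delta\II=O(L^{-9/10})$. By \eqref{Sprime}, the carrier $p_0$ therefore contributes $2\Gamma p_0^{-2}L^{-1}(S'+O(L^{-1/2}))$ to $\omega_*(\sE,\delta w)(T)$.

The $g_i$-components of $\sE$ and $\delta w$ start from zero and have forcing $O(\mu^{-1}L^C)$, so they have that size. Their weight in $\omega_*$, relative to that of $W$, is $O(\mu^{3/2}L^C)$. Their relative contribution is thus $O(\mu^{-1/2}L^C)$. Now \eqref{kick} gives (4). \qed

\section{The iteration}\label{S9}

Call a pair of solutions $U,\tilde U$ on $[0,T]$ \emph{admissible at frequency $\mu$} if their data have degree at most $\mu^2$ and the following conditions hold.
\begin{itemize}
\item[(H1)] Each of $\LL_U,\LL_{\tilde U}$ is $\mu^2$-solvable modulo one vector of degree at most $\mu^2$. The homogeneous solution with this datum grows with step $\nu^{-\kappa_2/9}$ on $[0,\ell]$. On $[0,\zeta^{1/2}]$ the propagators are bounded by $\mu^2$.
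\item[(H2)] $U-\tilde U$ is negligible on $[0,\ell/2]$.
\item[(H3)] Both satisfy (B1) and (B2), with the same parameters and the same $\psi$. The functions $B_i,R_i,\gamma$ and their variations are the same for both on $[0,\ell/2]$.
\end{itemize}

\begin{prop}\label{step}
Let $U,\tilde U$ be admissible at frequency $\mu$. After a shift of the time origin by $O(\zeta)$, there is a pair $U',\tilde U'$, admissible at frequency $\Lambda$, with
\[
\|U'-U\|_{L^\infty H^{s_0}}\le L^{-1/10},\qquad\|U'-U\|_{L^\infty X}\le\Lambda^{-1/2},
\]
and likewise for $\tilde U'-\tilde U$.
\end{prop}

\begin{proof}
Change $\tilde b$ by a negligible amount, so that it equals $b$ on $[0,\ell/3]$. This affects the profile equations only negligibly. Proposition \ref{env} then gives a common time shift, and envelopes $w,\tilde w$ which coincide on $[0,\ell/4]$. A symplectic propagator and its inverse have the same norm. So after the shift, $\LL_U$ is $\mu^C$-solvable modulo a moderate unit vector $e$, and the growth in (H1) persists. On $[0,2\tau^2]$ it is solvable modulo $\{0\}$ in both time directions. The same is true for $\tilde U$.

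\textbf{Step 1:} \emph{Approximate solutions which agree at early times.}
Construct $u_a,\tilde u_a$ by Proposition \ref{lift}. We claim that $u_a-\tilde u_a$ can be made negligible on $[0,\ell/8]$. Suppose that the terms found so far differ negligibly on $[0,t']$. By Proposition \ref{env}(1), every part of the next order preserves this property, except possibly the inversion of $\LL_{\tilde U}$.

There we solve for the difference of the two unknowns, using $\LL_{\tilde U}$. Its forcing is moderate, and negligible on $[0,t']$. On that interval, the response to the later forcing is a moderately bounded multiple of the growing solution. By (H1) it is negligible on $[0,t'-\nu^{-\kappa_2/9}]$. As $D\nu^{-\kappa_2/9}\ll\ell$, the claim follows.

We also have $\|u_a-U\|_X\le\e^2\mu^C$ and
\[
\|u_a-U\|_{H^{s_0}}\lesssim(\mu^3\Lambda)^{s_0-1/2}L^{-1/4}+\Lambda^{s_0-1}\mu^C\ll L^{-1/10}.
\]
In Steps 2 and 3, $u$ is any function as in Proposition \ref{lift}(3). The same arguments apply near $\tilde u_a$.

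\textbf{Step 2:} \emph{The new unstable direction.}
Let $e'$ be the unit vector in the direction $\iota\mathsf e$. For $t'\le\tau^2$, Proposition \ref{lift} with $Y_0=\{0\}$ shows that $\LL_u$ is $\mu^C$-solvable on $[0,t']$ modulo $e'$ alone. Lift $\sE$, normalized on $[0,t']$, and apply Remark \ref{compare}. It follows that the solution $E'$ with datum $e'$ grows with step $\Gamma^{-1/9}$ on $[0,\tau^2]$. Taking also $Y_1=\{0\}$, we see that the propagator is bounded by $\mu^C$ on $[0,L^{-1/7}]$.

Reversing time, we obtain a solution $\psi'$ on $[0,\tau^2]$ which is negligible for $t\ge\Gamma^{-1/9}$, has degree at most $\Lambda^2$ at $t=\tau^2$, and satisfies
\begin{equation}\label{psi}
\psi'=\iota Z^-+O_X(\e^3\mu^C).
\end{equation}
Here $Z^-$ is moderate with leading envelope $\sE^-$.

\textbf{Step 3:} \emph{The new direction controls the old one.}
On $[0,T]$, $\LL_u$ is $\mu^C$-solvable modulo the span of $e,e'$. Lift the solution $\sE$ of Proposition \ref{env}(4), and correct it to an exact solution
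\[
v=\iota Z^++O(\Lambda^{-10}),\qquad\LL_uv=0,\qquad v(0)=\alpha e+\alpha'e'.
\]
The variations of the masses along $\sE$ are negligible, so the leading term of $w_0^+$ can be taken negligible. By Step 2, on $[0,\tau^2]$ the function $v$ is the sum of a solution of size $\mu^C|\alpha|$ and a bounded multiple of $E'$. Hence
\begin{equation}\label{v0}
\|v(0)\|_X\le\mu^C|\alpha|+\text{negligible}.
\end{equation}

Next we lift the function $\psi$ of (B2). Vary $U$ in the direction $\psi$, and vary the frame by $\delta\mathsf x=-\int_t^T\av{f''(U)\psi}$. Differentiating \eqref{prof} gives its linearization with a moderate forcing. Solve this in powers of $\e$, with leading envelope $\delta w$. The resulting variation $\Psi$ of $U+\iota Z$, in the original coordinates, satisfies
\[
\LL_u\Psi=O(\Lambda^{-10}),\qquad\|\Psi\|_X\le\mu^C.
\]
At time $T$ both $\psi$ and $\delta\mathsf x$ vanish. So $\Psi(T)=\iota Z'$, with $Z'$ moderate and leading envelope $\delta w$ plus real multiples of the $iw_p$. The latter pair negligibly with $\sE$. By \eqref{omega} and Proposition \ref{env}(4),
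\[
|\omega(v,\Psi)(T)|\ge\e^4\mu^{-C}.
\]
But $\omega(v,\Psi)$ is constant up to $O(\Lambda^{-10})$. With \eqref{v0} this forces $|\alpha|\ge\e^4\mu^{-C}$.

We can therefore remove $e$ from the datum of any solution by subtracting a multiple of $v$. Since $\|v\|_X\le\e^2\mu^C$, the operator $\LL_u$ is solvable modulo $e'$ alone, with constant $\mu^C\Lambda\le\Lambda^2$. This proves (H1) at frequency $\Lambda$.

\textbf{Step 4:} \emph{Exact solutions.}
Lemma \ref{shadow} and interpolation give a solution $U'$ within $\Lambda^{-0.9D}$ of $u_a$ in $H^3$. Using a time cutoff, let $\hat u$ equal $U'$ for $t\le\tau^2$ and $\tilde u_a$ for $t\ge2\tau^2$. By Step 1, it solves \eqref{gbo} up to $O(\Lambda^{-0.8D})$, and it is equally close to $\tilde u_a$. Apply Lemma \ref{shadow} to $\hat u$. This gives a solution $\tilde U'$ within $\Lambda^{-D/2}$ of $\tilde u_a$ in $H^3$, such that $r=\tilde U'-U'$ has its datum in the new unstable direction.

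Let $N(t)=\sup_{[0,t]}\|r\|_X$ for $t\le\tau^2$. On $[0,t]$, $r$ is a multiple of the growing solution plus $O(\Lambda^CN(t)^{3/2})$, by \eqref{quad}. Since $N(t)\lesssim\Lambda^{-D/2}$, we get
\begin{equation}\label{half}
N(t-\Gamma^{-1/9})\le\tfrac12N(t).
\end{equation}
Iterating, $N(\tau^2/2)\le\exp(-\Gamma^{1/10})$. This is (H2).

\textbf{Step 5:} \emph{Verification of (H3).}
In the old frame, $f'''(U')=b+\e f^{(4)}(U)\mathcal W_0+O(\e^2\mu^C)$. Put $\mathcal B=f^{(4)}(U)e^{i\phi}$, so that $|\av{\mathcal B}|\sim1$. Let $j_i=j+i$, with $j$ from Proposition \ref{env}(3). Up to a common moderate phase, the Fourier coefficient of $f'''(U')$ at $l_i'=p_0\Lambda+j_i$ is
\[
\e e^{-i(p_0^2\Lambda^2+2p_0\Lambda j_i)t}\Big(\av{\mathcal B}\beta_i+\sum_{d\ne0}\hat{\mathcal B}(d)\hat w_{p_0}(j_i-d)e^{2ip_0\Lambda dt}+O(\e\mu^C)\Big).
\]
The sum equals $\p_tR+O(\e^2\mu^C)$ with $R=O(\e^2\mu^C)$.

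Next, $\av{f'(U')}-\av{f'(U)}$ is $\e^2$ times a moderate function of $(t,\sigma)$, up to $O(\e^3\mu^C)$. Hence the new frame differs from the old one by a constant, plus $\e^2$ times a moderate function of $t$, plus $O(\e^3\mu^C)$. The change of frame thus multiplies the two coefficients by constant phases and by a common moderate phase, up to $O(\e\mu^C)$. Take complex conjugates, and absorb the integer $2v$ of Proposition \ref{env}(3) into $n_2$. That statement now gives (B1) at frequency $\Lambda$, with $\mathfrak a=\e|\beta_1(0)|$ and $\gamma=\av b$.

For (B2), take $\psi'$ from Step 2 with $u=U'$, and cut it off before $t=\tau^2/4$. It is $\Lambda$-moderate by Lemma \ref{reg}. By \eqref{psi} and the $H^{s_0}$-bound for $U'$, the preceding computation applies to $f^{(4)}(U')\psi'$ and to $\int_t^T\av{f''(U')\psi'}$, with $w$ varied along $\sE^-$. Variations of the common phases affect neither $|B_1|$ nor $B_2/B_1$. So Proposition \ref{env}(3) gives (B2).

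By (H2), the same $\psi'$ serves for $\tilde U'$. On $[0,\tau^2]$ the two expansions differ negligibly, and the difference can be moved into the error terms. All estimates passed to the next step hold with a power of $\mu$ to spare or follow from Theorem \ref{T2} and Lemma \ref{reg}. So the constants do not accumulate.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Psep}]
Take $0<|m|\ll\eta$, a large integer $\mu_0$, $\mu_{n+1}=\mu_n^K$, and $T=1/4$. Apply Proposition \ref{lift} and Lemma \ref{shadow} with $\mu=\mu_0$, $U=m$, the single carrier $p=1$, and $w(0)=\mu_0^{-1}(1+e^{iy})$. Here $w$ is free up to a relative error $O(\mu_0^{-2})$, and $Y_0=Y_1=\{0\}$. We obtain a solution $U_1$ whose linearized propagator is bounded by $\mu_1$. By the computation in Step 5, it satisfies (B1) at frequency $\mu_1$.

Carry out the construction of Proposition \ref{step} for $U_1$ alone. There is no old unstable direction, so (B2) and Step 3 are not needed. This gives $U_2$. By continuity, we can add a multiple of the new unstable direction to its datum so that the resulting solution $\tilde U_2$ satisfies
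\[
\|\tilde U_2-U_2\|_{L^\infty X}=\mu_2^{-D/2}=:d_0.
\]
Steps 2 and 5 and the argument for \eqref{half} show that $U_2,\tilde U_2$ is admissible at frequency $\mu_2$. By (H2), the distance $d_0$ is attained at a time at least $\frac12\mu_1^{-2\kappa_3}$.

Now iterate Proposition \ref{step}. The time shifts add up to less than $1/8$. Those after the second stage add up to $O(\mu_1^{-\kappa_1/3})$, so the time at which $d_0$ is attained is never discarded. The increments in $H^{s_0}$ have a small sum. The increments in $X$ after the second stage sum to $O(\mu_2^{-K/2})\ll d_0$. Hence $\|U_n-\tilde U_n\|_{L^\infty X}\ge d_0/2$ for all $n\ge2$, whereas $U_n(0)-\tilde U_n(0)\to0$ by (H2).
\end{proof}

\end{document}
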